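\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\e}{\varepsilon}
\newcommand{\n}{\mathbf n}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[Transonic Flow with Stagnation and Cavitation]
{Vanishing Viscosity Limit for Transonic Flow with Stagnation and Cavitation}
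\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A viscous approximation is designed for planar steady irrotational flow of a
polytropic gas with $\gamma\in(1,3)$. Its solutions are shown to converge,
along a subsequence, to an entropy solution, with no hypothesis on stagnation,
cavitation, or the flow angle. In particular, an entropy solution is obtained
outside any Lipschitz obstacle for every subsonic free stream. It has zero
mass flux through the obstacle and tends to the free stream in the mean. The
proof rests on a compensated compactness framework which covers the whole
closed phase disc and requires only the entropy pairs that are regular at
stagnation. The commutation identity is shown to force exponential moments on
the Young measure, after which the singular entropy pairs become available.
\end{abstract}
\maketitle

\section{Introduction}

Morawetz \cite{Mor85,Mor95} proposed to construct steady transonic potential
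flows past an airfoil as limits of viscous flows, with compensated compactness
supplying the strong convergence. A slow free stream produces a smooth
subsonic flow, by the work of Shiffman \cite{Shif} and Bers \cite{Bers}. For a
faster free stream, still subsonic, supersonic pockets and shocks appear and
the equations change type. Morawetz's convergence theorem for this regime
assumes that the viscous flows stay away from stagnation, stay away from
cavitation, and have bounded flow angles; see the survey \cite{Chen}.

Chen-Slemrod-Wang \cite{CSW} supplied a viscous system for $\gamma\in[1,3)$
and treated cavitation by invariant regions. Their convergence theorem
\cite[Theorem 9.1]{CSW} is set in a bounded domain. It assumes a uniform lower
bound on the speed away from the obstacle and, through
\cite[Proposition 8.1]{CSW}, a bound on the angle. The slip condition is
obtained as an inequality. Results without such assumptions are known when the
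flow stays on one side of the sonic circle. Sonic-subsonic flows are treated
in \cite{CDSW,HWW}. Chen-Giron-Schulz \cite{CGS} constructed everywhere
supersonic flows for $\gamma=3$, with cavitation allowed and again with an
inequality on the obstacle. To our knowledge, the problem has remained open
for flows that are allowed to cross the sonic circle.

In this paper all three of Morawetz's assumptions are removed for
$1<\gamma<3$. We use a viscous system of the form introduced in \cite{CSW},
with a different coefficient and different boundary conditions. Its solutions
exist, and a subsequence converges almost everywhere to an entropy solution
with $\rho\,(u,v)\cdot\n=0$ on the obstacle. This holds in every bounded
Lipschitz domain for every far field speed $q_\infty$ between zero and the
cavitation speed. It also holds in the whole exterior of a Lipschitz obstacle
for every subsonic $q_\infty$, and there
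\[
\int_{x^2+y^2<r^2}|(u,v)-(q_\infty,0)|^2\,dxdy\le C_\delta\,r^\delta
\qquad\text{for all } r\ge1,\ \delta>0 .
\]
No smallness, convexity, or symmetry is required. The precise statement is
Theorem \ref{main}.

The main difficulty is that the entropy pairs which reduce the Young measure
grow like $q^{-k}$ at stagnation or like $e^{\kappa\theta}$ in the angle, and
their dissipation cannot be estimated. We estimate only the bounded pairs
given by Chaplygin's regular solutions \cite{Chap}, at non-integer as well as
integer frequencies. The commutation identity is then continued analytically
in the frequency. After that, the use of singular solutions to separate
subsonic from supersonic states follows Morawetz, and the comparison of
growing and decaying exponential entropies follows DiPerna \cite{DiP}. Both
arguments are given in full, in a form that allows cavitation and unbounded
support. The basic entropy pair is due to Osher-Hafez-Whitlow \cite{OHW} and
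was used for the dissipation estimate in \cite{CSW}. On the cavitation circle
our pairs reduce to the entropies of the eikonal equation \cite{DKMO,RS}. The
far field is treated by a blow-up argument of the kind used in partial
regularity theory \cite{Evans}.

Some questions are left open. Cavitation is allowed in our solutions, and the
slip condition concerns the mass flux, so it says nothing about the velocity
in a vacuum. As in \cite{CSW,CGS}, the entropy inequality involves a
real-valued angle; we do not show that the jumps of this angle are smaller
than $\pi$. Uniqueness and the value of the circulation are not addressed. The
cases $\gamma=1$ and $\gamma\ge3$, and the exterior problem with a sonic or
supersonic free stream, are not covered.

Eight sections follow. Section 2 states the equations and the viscous problem.
In Section 3 we construct the entropy pairs, and in Section 4 we estimate
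their dissipation. In Section 5 we determine the measures that satisfy the
commutation identity, and in Section 6 we deduce the compactness framework.
Section 7 contains the far field estimate and Section 8 the convergence
theorem. The viscous problem is solved in Section 9.

\section{Flow Equations and the Viscous Problem}

Throughout, $1<\gamma<3$. We write $w=(u,v)=q(\cos\theta,\sin\theta)$,
$w^\perp=(-v,u)$, and $m=\rho w$. The density, the sound speed, and the Mach
number are given by
\[
c^2=\rho^{\gamma-1}=1-\frac{\gamma-1}2q^2,\qquad M=\frac qc,\qquad
0\le q\le q_{cav}:=\sqrt{\frac2{\gamma-1}} .
\]
A state is subsonic if $q<q_{cr}:=\sqrt{2/(\gamma+1)}$. The potential flow
system is
\begin{equation}\label{pf}
\dv m=0,\qquad \curl w=-\dv w^\perp=0 .
\end{equation}
The far field velocity is $w_\infty=(q_\infty,0)$ with $0<q_\infty<q_{cav}$.
Set
\begin{equation}\label{Qstar}
Q^*=(1+\rho f)\,w-\theta\,w^\perp,\qquad
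f(q)=-\int_{q_\infty}^q\frac{dq}{\rho q}.
\end{equation}
The function $\rho qf$ tends to zero at both ends of $(0,q_{cav})$.

\begin{definition}\label{def}
A pair of measurable functions $q\in[0,q_{cav}]$, $\theta\in\R$ on an open set
is an entropy solution if $q\theta\in L^1_{loc}$ and if \eqref{pf} and
$\dv Q^*\le0$ hold in the sense of distributions.
\end{definition}

Up to a multiple of $m$, the field $-Q^*$ is the pair generated by $H^*$ in
\cite{CSW}. The direction of the inequality is the one given by the
dissipation identity \cite[(8.3)]{CSW} and adopted in \cite{CGS}. At a normal
shock with constant $\theta$, it says that the speed drops.

Introduce the variables
\[
\sigma=\int_0^\rho\frac{d\rho}{q^2}\in[0,\infty),\qquad V=(\sigma,\theta),
\qquad F(V)=(m,-w^\perp).
\]
The phase space is $\Pi=\{\sigma\ge0\}=\{0<q\le q_{cav},\ \theta\in\R\}$.
Cavitation is $\sigma=0$, stagnation is $\sigma\to\infty$, and the far field
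state is $V_\infty=(\sigma_\infty,0)$. A subscript $\infty$ denotes the value
at $V_\infty$, and
\[
g(V)=\min\{1,|V-V_\infty|\}.
\]

Let $\Omega$ be a bounded connected Lipschitz domain with outward normal $\n$.
Its boundary is the disjoint union of two Borel sets, the obstacle boundary
$\Gamma_1$ and the far field boundary $\Gamma_2$, and $\Gamma_2$ has positive
length $|\Gamma_2|$. The viscous problem is
\begin{equation}\label{visc}
\begin{cases}
\dv m=\e\Delta\sigma,\qquad \curl w=\e\Delta\theta &\text{in }\Omega,\\
\e\partial_\n\sigma=m\cdot\n,\qquad \e\partial_\n\theta=-q\,\theta^\flat
 &\text{on }\Gamma_1,\\
F\n-\e\partial_\n V=F_\infty\n+L(V-V_\infty)&\text{on }\Gamma_2 .
\end{cases}
\end{equation}
Here $0<\e\le1$, $\theta^\flat=\operatorname{sign}(\theta)(|\theta|-2\pi)_+$,
and $L$ is a large constant, depending only on $\gamma$ and $q_\infty$, which
is fixed in Section 4. In the notation of \cite{CSW}, the viscosity
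coefficients are $\sigma_1=1$ and $\sigma_2=q^{-2}$. By a solution we mean
$V\in H^1(\Omega)\cap C(\bar\Omega)$, with $\sigma>0$ on $\bar\Omega$, such
that
\begin{equation}\label{weak}
\int_\Omega(\e\nabla V-F(V)):\nabla\phi+\int_{\partial\Omega}\mathbf b\cdot\phi=0
\qquad\text{for all }\phi\in H^1(\Omega;\R^2),
\end{equation}
where $\mathbf b=(0,\,q\theta^\flat-w^\perp\cdot\n)$ on $\Gamma_1$ and
$\mathbf b=F_\infty\n+L(V-V_\infty)$ on $\Gamma_2$. Solutions exist by Theorem
\ref{exist}. \emph{We always extend $V$ by $V_\infty$ outside $\Omega$.}

The disc of radius $r$ about the origin is $D_r$. For $X,\tilde X\in\C^2$ we
put
\[
X\times\tilde X=X_1\tilde X_2-X_2\tilde X_1,\qquad
h(X)=\frac1{2i}\,X\times\bar X\in\R .
\]
The letters $C$ and $c_*$ denote positive constants which may change from line
to line.

\section{Entropy Pairs via Separation of Variables}

An entropy pair is a smooth $\C^2$-valued function $Q$ on $\{\sigma>0\}$ such
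that $dQ=B\,dm+A\,dw^\perp$ for some scalar functions $A,B$. Equivalently,
$dQ=\Lambda\cdot dF$ with $\Lambda=(B,-A)$. Write $Q=aw+\beta w^\perp$, and
let a dot denote $q\,\partial_q$. We have $\dot\rho=-M^2\rho$ and
$\dot\sigma=-\rho/c^2$. Comparing the coefficients of $w$ and $w^\perp$, we
see that $Q$ is an entropy pair exactly when
\begin{equation}\label{ent}
a+\beta_\theta=\rho B,\qquad \beta-a_\theta=A=\beta+\dot\beta,\qquad
\rho\dot B=A_\theta .
\end{equation}
Equality of the mixed derivatives of $Q$ gives $\dot A=-\rho(1-M^2)B_\theta$.
Hence the potential $\Phi=Q-\Lambda\cdot F$ and the Jacobian
$\Lambda'=\partial\Lambda/\partial V$ are
\begin{equation}\label{jac}
\Phi=-\beta_\theta w+a_\theta w^\perp,\qquad
\Lambda'=\begin{bmatrix}-A_\theta\,\omega^{-2}&B_\theta\\
(q^2-c^2)B_\theta&-A_\theta\end{bmatrix},\qquad
\omega:=\frac\rho c=\rho^{\frac{3-\gamma}2}\le1 .
\end{equation}
Note that $d\Phi=-d\Lambda\cdot F$ and $h(Q)=q^2\im(a\bar\beta)$.

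We begin with the pairs that are regular at stagnation. Put
\[
\zeta=\log\frac{q_{cav}}q-i\theta,\qquad\text{so that}\quad \re\zeta\ge0,\quad
e^{-k\zeta}=\Big(\frac q{q_{cav}}\Big)^ke^{ik\theta},
\]
and let $\C_*=\C\setminus\{-1,-2,\dots\}$.

\begin{lemma}\label{chap}
For $k\in\C_*$ there is an entropy pair $Q_k$ with
\[
N_k:=(a,\beta,A,\omega B)=e^{-k\zeta}\hat N_k(q),
\]
where $\hat N_k(q)$ is holomorphic in $k$ and bounded on $(0,q_{cav})$,
locally uniformly in $k$. The first two components of $\hat N_k(q)$ extend
continuously to $\C_*\times[0,q_{cav}]$ and equal $(i,1)$ at $q=0$. Moreover:
\begin{enumerate}
\item[(i)] $Q_0=im+w^\perp$ and $\hat N_0=(i\rho,1,1,i\omega)$;
\item[(ii)] $a=-ik\beta$ at $q=q_{cav}$, and $\beta\ne0$ there unless $k$ lies
in a discrete set;
\item[(iii)] $h(Q_k)=\rho q^2|e^{-k\zeta}|^2$ if $\re k=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set $\beta=e^{-k\zeta}y_1(q)$ and $B=ie^{-k\zeta}y_2(q)$. Then \eqref{ent}
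reads
\begin{gather*}
a=ie^{-k\zeta}(\rho y_2-ky_1),\qquad
A=e^{-k\zeta}\big((1-k^2)y_1+k\rho y_2\big),\\
\dot y_1=-k(1+k)y_1+k\rho y_2,\qquad
\dot y_2=k(1-k^2)\rho^{-1}y_1-k(1-k)y_2 .
\end{gather*}
The coefficients are analytic in $q^2$. At $q=0$ the coefficient matrix has
eigenvalues $0$ and $-2k$, and it annihilates $(1,1+k)$. For $k\in\C_*$, the
method of Frobenius gives a power series solution in $q^2$ with this initial
value, holomorphic in $k$.

Since $\omega$ decreases in $q$, the function $\Xi=|y_1|+\omega|y_2|$
satisfies $\Xi(q)\le\Xi(q_1)+C\int_{q_1}^q c^{-1}\Xi\,dq$ for $q\ge q_1>0$. As
$c^{-1}$ is integrable, $\Xi$ is bounded. Therefore $\dot y_1$ is bounded and
$\rho y_2=c\,\omega y_2\to0$ at cavitation. This proves the bounds, the
continuity, and the first part of (ii). For $k=0$ we have $y_1=y_2=1$. This
gives (i) and shows that the holomorphic function $k\mapsto y_1(q_{cav})$ is
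not identically zero. If $\re k=0$, the equations show that $\re(y_2\bar y_1)$
is constant, hence equal to $1$, and (iii) follows.
\end{proof}

In particular, for $l\ge0$ in a bounded set and $0<k\le1$,
\begin{equation}\label{diff}
N_{l+k}=e^{-k\zeta}N_l+O(k),\qquad
|N_{l+k}-N_l|\le C\min\{1,k(1+|\zeta|)\}.
\end{equation}

\begin{lemma}\label{pos}
There are a dyadic rational $\tau>0$ and $c_0>0$ such that
\begin{equation}\label{pos0}
h(Q_0)-c_0h(Q_\tau)\ge c_*q^2\quad\text{on }\Pi .
\end{equation}
More generally, let $\Sigma$ be a compact subset of $i\R$ or of
$\{\re k\le0,\ \im k\ne0\}$. For each $k\in\Sigma$ there are $t_i\in[0,C]$ and
$c_i\in[-C,C]$, $i=1,2,3$, such that
\[
\sum_i c_i\,h(Q_{k+t_i})\ge c_*q^2|e^{-k\zeta}|^2\quad\text{on }\Pi,
\]
where $C$ and $c_*$ depend only on $\Sigma$ and $\gamma$.
\end{lemma}

\begin{proof}
Let $k\in i\R$. Choose a dyadic $\tau>0$ such that $k+\tau$ is not in the
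discrete set of Lemma \ref{chap}(ii). After division by $q^2|e^{-k\zeta}|^2$,
the function $h(Q_k)$ becomes $\rho$, and $-h(Q_{k+\tau})$ becomes a
continuous function on $[0,q_{cav}]$ which is positive at $q_{cav}$. So
$h(Q_k)-c_0h(Q_{k+\tau})$ has the required lower bound for small $c_0$. The
same $\tau$ and $c_0$ serve for nearby $k$, which gives uniformity.

If $\re k<0$, then $h(Q_k)\ge\frac12q^2|e^{-k\zeta}|^2$ for small $q$. Adding
a large multiple of the combination already found at $i\im k$ takes care of
the other values of $q$.
\end{proof}

Next we construct the pairs that vanish at cavitation. Let
\[
\mu=\int_0^\rho\frac{c^2}{q^2}\,d\rho,\qquad P(\mu)=\frac{M^2-1}{\rho^2},
\qquad\alpha=\frac a\rho .
\]
Then \eqref{ent} is equivalent to $\beta_\mu=\alpha_\theta$,
$\alpha_\mu=P\beta_\theta$. This is the generalized Tricomi equation of
\cite{CSW} for $(\alpha,\beta)=(H_\mu,H_\theta)$. The subsonic states are
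those with $\mu>\mu_{cr}:=\mu|_{q=q_{cr}}$. Direct calculation gives
\begin{equation}\label{P}
-P'=\frac{(\gamma+1)M^4}{\rho^3}>0,\qquad P>-1,\qquad
-P'\ge2P+1\ \text{ on }(0,\mu_{cr}],
\end{equation}
and $P\le C\mu^{-1-1/\gamma}$. Since $\mu P$ is integrable at $0$, the
Volterra equation
\begin{equation}\label{volt}
\psi_k(\mu)=\mu-k^2\int_0^\mu(\mu-t)P(t)\psi_k(t)\,dt
\end{equation}
defines a solution of $\psi''+k^2P\psi=0$ which is entire in $k$. As
$\mu\to0$ we have $\psi_k/\mu\to1$, $\psi_k'\to1$, and $P\psi_k^2\to0$,
locally uniformly in $k$. For $k\neq0$, let $Q_k^w$ be the entropy pair with
\[
\beta=\psi_ke^{ik\theta},\qquad \alpha=\frac{\psi_k'}{ik}\,e^{ik\theta}.
\]
It vanishes at cavitation. For real $k>0$ put $\psi=\psi_k$ and $y=\psi'/k$.
For two states $V,\tilde V$ with positive density, define
\begin{equation}\label{Delta}
\begin{split}
\Delta_k(V,\tilde V)&=-\im\big((\alpha-\tilde\alpha)\overline{(\beta-\tilde\beta)}\big)\\
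&=(y-\tilde y)(\psi-\tilde\psi)
+(y\tilde\psi+\tilde y\psi)\big(1-\cos k(\theta-\tilde\theta)\big).
\end{split}
\end{equation}

\begin{lemma}\label{ell}
There is a sequence $k_n\to\infty$ such that, for $k=k_n$ and after $\psi_k$
is multiplied by a nonzero real constant, the following hold.
\begin{enumerate}
\item[(i)] On $\{\mu>\mu_{cr}\}$ the functions $\psi,y,\psi',y'$ are positive.
Thus $\Delta_k\ge0$ for two subsonic states, with equality only if
$\mu=\tilde\mu$.
\item[(ii)] $\Delta_k\ge-k^C$ for any two states.
\item[(iii)] Given $\mu_1>\mu_{cr}$, we have $\Delta_k\ge e^{c_*k}$ whenever
$\mu\ge\mu_1$, $\tilde\mu\le\mu_{cr}$, and $n$ is large.
\end{enumerate}
\end{lemma}

\begin{proof}
By Sturm comparison, the number of zeros of $\psi_k$ in $(0,\mu_{cr})$ tends
to infinity with $k$. The Pr\"ufer angle at $\mu_{cr}$ is continuous in $k$,
so $\psi_k'(\mu_{cr})=0$ along a sequence $2\le k_n\to\infty$. Normalize
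$\psi(\mu_{cr})=1$. Then (i) holds because $P<0$ on the subsonic side.

On $(0,\mu_{cr})$, \eqref{P} shows that $\psi^2+y^2/P$ increases to $1$ and
that $y^2+P\psi^2$ decreases. Hence $|\psi|\le1$ and $|y|\le|y(0)|$ there. By
\eqref{volt}, $|\psi(\mu)|\ge\frac12|\psi'(0)|\mu$ at $\mu=k^{-C}$ if $C$ is
large. So $|y|\le K:=k^{C}$ on $(0,\mu_{cr}]$, which proves (ii) when neither
state is subsonic.

On the subsonic side, $y^2=-2\int_{\mu_{cr}}^\mu P\psi\psi'\le\psi^2$. Also
$\psi\le1+Cky$. This follows from convexity for $\mu\le\mu_{cr}+1$, and then
from $y^2\ge c_*(\psi^2-\psi(\mu_{cr}+1)^2)$ for larger $\mu$. If $V$ is
subsonic and $\tilde V$ is not, then
\[
\Delta_k\ge\psi\,(y-K-1)-K .
\]
Either $y\ge K+1$, or $\psi$ is bounded by a power of $k$. This proves (ii).
Finally, comparison with a constant coefficient equation shows that $y(\mu_1)$
grows exponentially in $k$, which gives (iii).
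\end{proof}

For $\kappa\ge1$, let $\psi^-=\psi_{i\kappa}$, and let $\psi^+$ solve
$\psi''=\kappa^2P\psi$ with $\psi(\mu_{cr})=1$, $\psi'(\mu_{cr})=0$. Both are
positive on $(0,\mu_{cr}]$. They give entropy pairs which on that interval
have the form
\begin{equation}\label{pm}
\beta^\pm=\psi^\pm e^{\pm\kappa\theta},\qquad
\alpha^\pm=-\ell^\pm\beta^\pm,\qquad
\ell^\pm=\mp\frac{(\psi^\pm)'}{\kappa\psi^\pm}.
\end{equation}
Let $W(\mu)=\int_\mu^{\mu_{cr}}\sqrt P$, so that $\theta\pm W$ are the Riemann
invariants.

\begin{lemma}\label{hyp}
On $(0,\mu_{cr}]$,
\[
0\le\ell^+\le\sqrt P<\ell^-,\qquad
-\partial_\kappa\ell^-\ge\frac1{4\kappa^2},\qquad
\lim_{\kappa\to\infty}\frac{\log\psi^+}\kappa=W .
\]
\end{lemma}

\begin{proof}
The quantity $\psi'^2-\kappa^2P\psi^2$ increases in $\mu$. It equals $0$ at
$\mu_{cr}$ for $\psi^+$, and $1$ at $0$ for $\psi^-$. Since $\psi^+$ decreases
and $\psi^-$ increases, the first assertion follows. The Riccati equation for
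$\ell^+$ gives $\int_\mu^{\mu_{cr}}(P-(\ell^+)^2)=\ell^+(\mu)/\kappa\to0$.
Hence $\kappa^{-1}\log\psi^+=\int_\mu^{\mu_{cr}}\ell^+\to W$.

Write $\ell=\ell^-$, $G=\ell-P/\ell>0$, and $d=-\partial_\kappa\ell$. From
$\ell'=\kappa(P-\ell^2)$ we obtain
\[
G'=-\kappa\ell G\Big(1+\frac P{\ell^2}\Big)-\frac{P'}\ell,\qquad
d'=\ell G-2\kappa\ell d .
\]
As $\mu\to0$, $\kappa\mu\ell\to1$ locally uniformly for complex $\kappa$, so
$G$ and $d$ tend to $+\infty$. Each therefore attains its minimum on
$(0,\mu_{cr}]$ at a point where its derivative is nonpositive. At the minimum
point of $G$ this gives $G\ge-P'/(2\kappa\ell^2)$. If $\ell^2\le2P+1$ there,
then $G\ge1/(2\kappa)$ by \eqref{P}; otherwise $G\ge\ell/2\ge1/2$. So
$G\ge1/(2\kappa)$ everywhere. At the minimum point of $d$ we get
$d\ge G/(2\kappa)\ge1/(4\kappa^2)$.
\end{proof}

\section{Weighted Bounds for the Entropy Dissipation}

For $\xi\in\R^2$ and an entropy pair $Q$, set
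\[
|\xi|_V^2=\omega^{-2}\xi_1^2+\xi_2^2\ge|\xi|^2,\qquad
[Q]=|A_\theta|+\omega|B_\theta| .
\]
By \eqref{jac}, $|\tilde\xi\cdot\Lambda'\xi|\le C[Q]\,|\xi|_V|\tilde\xi|_V$.
Since $1+q^2-c^2=\frac{\gamma+1}2q^2$, every real pair satisfies
\begin{equation}\label{form}
\xi\cdot\Lambda'\xi\ge
\Big(-A_\theta-\frac{\gamma+1}4q^2\omega|B_\theta|\Big)|\xi|_V^2 .
\end{equation}
The pair $Q^*$ has $\Lambda=(f,\theta)$ and $\xi\cdot\Lambda'\xi=|\xi|_V^2$.
Our viscosity is chosen so that, with
$b_\gamma=\frac{3-\gamma}{2(\gamma-1)}>0$,
\[
\frac{\gamma+1}4q^2\omega=(b_\gamma+1)(1-c^2)c^{2b_\gamma}
\le t_\gamma:=\Big(\frac{b_\gamma}{b_\gamma+1}\Big)^{b_\gamma}<1 .
\]
We can therefore fix $s\in(\frac12,1)$ with $t_\gamma\tan(s\pi/2)<1$. Let
$Z=(1+|\zeta|)^s$.

The pair $-\im\partial_kQ_k|_{k=0}$ has $\beta=-\theta$. By \eqref{ent}, it
equals $Q^*+f_0m$ for a constant $f_0$. For $0<k\le1$, define $R_k$ by
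\begin{equation}\label{Rk}
-\frac1k\im(Q_k-Q_0)-f_0m=Q^*+R_k .
\end{equation}
Then $R_k=O(k)$, with all derivatives, locally uniformly in $\{\sigma>0\}$.
The $\theta$-derivative of $(a,\beta,A,\omega B)$ for $R_k$ is
$-\re(N_k-N_0)$. In particular, by \eqref{diff},
\begin{equation}\label{Rkb}
[R_k]\le Ck^sZ .
\end{equation}

\begin{lemma}\label{sharp}
There is a real entropy pair $Q^\sharp$ with $\Lambda_\infty=0$,
$A|_{\theta=0}=0$, and
\[
\xi\cdot\Lambda'\xi\ge c_*Z|\xi|_V^2,\qquad [Q^\sharp]\le CZ,\qquad
|\Phi|\le CqZ .
\]
\end{lemma}

\begin{proof}
Take $Q^\sharp=C_0Q^*-\int_0^1R_k\,k^{-1-s}dk+C_1m$, with $C_1$ chosen so that
$B_\infty=0$. For real $k$ the coefficient $A$ of $Q_k$ is real at $\theta=0$,
so the coefficient $A$ of $Q^\sharp$ vanishes there. The two upper bounds
follow by integrating the second estimate in \eqref{diff}. For $\re\zeta\ge0$,
\[
\int_0^1(1-e^{-k\zeta})k^{-1-s}dk=c_s\zeta^s+O(1),\qquad
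c_s=\Gamma(1-s)/s .
\]
The first estimate in \eqref{diff} then gives
\[
-A_\theta=C_0+c_s\re\zeta^s+O(1),\qquad
\omega B_\theta=c_s\,\omega\im\zeta^s+O(1),
\]
with errors independent of $C_0$. So the bracket in \eqref{form} is at least
\[
C_0-C+c_s|\zeta|^s\Big(\cos\frac{s\pi}2-t_\gamma\sin\frac{s\pi}2\Big),
\]
and it suffices to take $C_0$ large.
\end{proof}

Let $V$ solve \eqref{visc}, let $Q$ be an entropy pair, and let
$\varphi\in C_c^\infty(\R^2)$. We insert $\phi=\varphi\Lambda(V)$ in
\eqref{weak} and use $\dv\Phi(V)=-F:\nabla\Lambda(V)$. The result is
\begin{equation}\label{id}
\int_{\R^2}(Q(V)-Y)\cdot\nabla\varphi
=\e\int_\Omega\varphi\,\nabla V:\Lambda'\nabla V+\int_{\partial\Omega}\varphi J,
\end{equation}
where $Y=\e\Lambda\cdot\nabla V$ in $\Omega$, $Y=0$ outside, and
$J=\Lambda\cdot\mathbf b+(\Phi-Q_\infty)\cdot\n$. With $U=V-V_\infty$ and
$V_t=V_\infty+tU$, we have
\begin{align}
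J&=-A\,(q\theta^\flat-w^\perp\cdot\n)+(\Phi-Q_\infty)\cdot\n
&&\text{on }\Gamma_1,\label{J1}\\
J&=L\Lambda_\infty\cdot U+\int_0^1\big(LU-(F(V_t)-F_\infty)\n\big)\cdot
\Lambda'(V_t)U\,dt&&\text{on }\Gamma_2 .\label{J2}
\end{align}
Moreover,
\begin{equation}\label{FU}
|(F(V_t)-F_\infty)\n|_{V_t}\le C|U|_{V_t}.
\end{equation}
Indeed, on $\{\sigma\ge\sigma_\infty/2\}$ the flux $F$ is Lipschitz and
$\omega^{-1}$ is bounded. If $V_t$ is outside this set, then
$|U_1|\ge\sigma_\infty/2$, and $F$ is bounded.

We now fix $L>|m_\infty|/\sigma_\infty$ so large that, on $\Gamma_2$, $J\ge0$
for $Q^*$ and $J\ge\int_0^1Z(V_t)|U|_{V_t}^2dt$ for $Q^\sharp$. This is
possible by \eqref{J2}, \eqref{FU}, and Lemma \ref{sharp}.

\begin{proposition}\label{energy}
Every solution of \eqref{visc} satisfies
\[
\e\int_\Omega Z|\nabla V|_V^2+\int_{\Gamma_2}\int_0^1Z(V_t)|U|_{V_t}^2\,dt
+\int_{\Gamma_1}q\theta^2\le C|\Gamma_1|,
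\]
where $C$ depends only on $\gamma$ and $q_\infty$.
\end{proposition}

\begin{proof}
Apply \eqref{id} to $Q^\sharp$ with $\varphi=1$ near $\bar\Omega$. The left
side vanishes. Since $-A_\theta\ge c_*Z$, the function $-A$ has the sign of
$\theta$, and $c_*|\theta|Z\le|A|\le C|\theta|Z$. Thus, on $\Gamma_1$,
\[
J\ge q|A|(|\theta^\flat|-1)-CqZ-C\ge c_*q\theta^2-C .
\]
In the last step we used that $qZ$ is bounded when $\theta$ is bounded.
\end{proof}

\begin{proposition}\label{prod}
For $k\ge0$ we have $\dv Q_k(V)=\dv Y_k+\mathfrak n_k$ in $\R^2$, where
$\mathfrak n_k$ is a measure and
\[
\|Y_k\|_{L^2}\le C\sqrt\e,\qquad
\|\mathfrak n_k\|_*:=|\mathfrak n_k|(\R^2\setminus\Gamma_2)
+\frac{|\mathfrak n_k|(\Gamma_2)}{1+|\Gamma_2|^{1/2}}\le C .
\]
For $0<k\le1$, with $\tau$ as in \eqref{pos0},
\begin{equation}\label{small}
\|\mathfrak n_k-\mathfrak n_0\|_*\le Ck,\qquad
\|\mathfrak n_{\tau+k}-\mathfrak n_\tau\|_*\le Ck^s .
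\end{equation}
The constants depend only on $\gamma$, $q_\infty$, $|\Gamma_1|$, and an upper
bound for $k$.
\end{proposition}

\begin{proof}
The decomposition is \eqref{id}, and
$|Y_k|\le\e(\omega|B|+|A|)|\nabla V|_V\le C\e|\nabla V|_V$.

Suppose a pair satisfies $[Q]\le\delta Z$ and $|\Lambda_\infty|\le\delta$. By
\eqref{J2}, \eqref{FU}, and Proposition \ref{energy}, the contributions of
$\Omega$ and $\Gamma_2$ to $\|\cdot\|_*$ are at most $C\delta$. Since
$\partial_\theta N_k=ikN_k$, \eqref{diff} allows $\delta=C$ for $Q_k$,
$\delta=Ck$ for $Q_k-Q_0$, and $\delta=Ck^s$ for $Q_{\tau+k}-Q_\tau$.

On $\Gamma_1$, \eqref{J1} gives $|J|\le C(1+q|\theta|)$ for $Q_k$. For the two
differences it gives
\[
|J|\le Ck\big(1+q(1+|\theta|)(1+|\zeta|)\big)\le Ck(1+q\theta^2).
\]
Proposition \ref{energy} bounds the integrals of these functions.
\end{proof}

\section{Exponential Moments and Reduction of Measures}

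Let $\lambda$ be a finite nonnegative measure on $\Pi$, and let $K$ be either
empty or a closed disc in $\{\sigma>0\}$. Denote by $\mathcal A_0$ the complex
span of $\{Q_k,\bar Q_k:k\ge0\}$. Let $\mathcal A$ be the space of entropy
pairs that are limits of elements of $\mathcal A_0$ in both $L^2(\lambda)$ and
$C^1(K)$. The next lemma replaces the a priori bounds on the speed and the
angle.

\begin{lemma}\label{mom}
Suppose that
\begin{equation}\label{rank}
\Big|\int h(Q)\,d\lambda\Big|\le
C_\lambda\big(\|Q\|_{L^1(\lambda)}+\|Q\|_{C^1(K)}\big)^2
\qquad\text{for all }Q\in\mathcal A_0 .
\end{equation}
Then $\int e^{T|\zeta|}d\lambda<\infty$ for every $T$. Furthermore,
$\mathcal A$ contains the pairs $Q_k^w$, $k\neq0$, and the pairs \eqref{pm}.
\end{lemma}

\begin{proof}
Inequality \eqref{rank} extends to $\mathcal A$. Put
$\varpi_k=q|e^{-k\zeta}|$. Call $k$ \emph{good} if $\varpi_k\in L^2(\lambda)$
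and $Q_{k+t}\in\mathcal A$ for all $t\ge0$. Then $0$ is good.

\medskip\noindent{\em Step 1:}\quad Let $\Sigma$ be as in Lemma \ref{pos}. We
show that there is $r>0$, depending only on $\Sigma$ and $K$, such that
\begin{equation}\label{expm}
\int\varpi_k^2\,e^{2r|\zeta|}d\lambda<\infty\qquad
\text{for every good }k\in\Sigma .
\end{equation}
Fix $n\ge1$ and $0<\delta<1/n$. Let $z=(e^{-\delta\zeta}-1)/\delta$, so that
$|z|\le\min\{|\zeta|,2/\delta\}$. For the frequencies $l=k+t_i$ of Lemma
\ref{pos}, consider the difference quotients
\[
T_i=\delta^{-n}\sum_{j=0}^n(-1)^{n-j}\binom nj Q_{l+j\delta}\in\mathcal A .
\]
By Cauchy's estimate, the $j$-th difference quotient in $l$ of $e^{l\zeta}Q_l$
is at most $qC^{j+1}j!$. The discrete Leibniz rule and
$|e^{-\delta\zeta}|\le1$ give
\[
|T_i-z^nQ_{k+t_i}|\le C\varpi_k\sum_{j=1}^n(Cn)^j|z|^{n-j}.
\]
Also $\|T_i\|_{C^1(K)}\le C^{n+1}n!$. Hence, for a large
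$L_1=L_1(\Sigma,K)$, we have $\|T_i\|_{C^1(K)}\le C(L_1n)^n$ and
\[
|T_i|\le C\varpi_k\max\{|z|,L_1n\}^n,\qquad
\sum_ic_i\,h(T_i)\ge c_*\varpi_k^2|z|^{2n}\quad\text{where }|z|>L_1n .
\]
The integral $I=\int_{|z|>L_1n}\varpi_k^2|z|^{2n}d\lambda$ is finite, because
$z$ is bounded. By \eqref{rank} and the Cauchy-Schwarz inequality,
\[
I\le C'(L_1n)^{2n}+C'\lambda\{|\zeta|>L_1n\}\,I,
\]
with $C'$ independent of $n$ and $\delta$. For large $n$ the last term is
absorbed. Letting $\delta\to0$, we obtain from Fatou's lemma that
$\int\varpi_k^2|\zeta|^{2n}d\lambda\le C''(L_1n)^{2n}$. Summing the series of
$\cosh(2r|\zeta|)$ proves \eqref{expm} for $r<1/(eL_1)$.

\medskip\noindent{\em Step 2:}\quad Decrease $r$ so that the $r$-neighborhood
of $\Sigma+[0,\infty)$ lies in $\C_*$. If $k\in\Sigma$ is good, \eqref{expm}
shows that $l\mapsto Q_l$ is holomorphic, with values in
$L^2(\lambda)\times C^1(K)$, on the $r$-neighborhood of $k+[0,\infty)$. On the
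half-line its values lie in the closure of $\mathcal A_0$. By the identity
theorem the same is true on the whole neighborhood. Thus every $l$ with
$|l-k|<r$ is good.

Since $r$ is uniform on $\Sigma$, goodness spreads from $0$ along the
imaginary axis, and then to the left along each line $\im k=\text{const}\ne0$.
As
\[
\varpi_k=q_{cav}\exp\big(-(1+\re k)\re\zeta-\theta\im k\big),
\]
all exponential moments are finite. The identity theorem now gives
$Q_k\in\mathcal A$ for all $k\in\C_*$.

\medskip\noindent{\em Step 3:}\quad The entropy pairs whose coefficients
$a,\beta$ depend on $\theta$ through the factor $e^{ik\theta}$ form a
two-dimensional space. If $k\notin\mathbb Z$, it contains $Q_k$ and
$\overline{Q_{-\bar k}}$. These are independent, since $a/\beta$ tends to $i$
and $-i$, respectively, as $q\to0$. So the whole space lies in $\mathcal A$.
Finally, $Q_k^w$ is continuous in $k\ne0$ and bounded by $Cq^{-C}$, locally
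uniformly in $k$. Dominated convergence covers the nonzero integers.
\end{proof}

\begin{proposition}\label{young}
Let $0<\lambda(\Pi)\le1$, and suppose that
\begin{equation}\label{comm}
\int Q\times\tilde Q\,d\lambda=\int Q\,d\lambda\times\int\tilde Q\,d\lambda
\qquad\text{for all }Q,\tilde Q\in\mathcal A_0 .
\end{equation}
Then $\lambda$ is a unit Dirac mass.
\end{proposition}

\begin{proof}
Lemma \ref{mom} applies with $K$ empty, and \eqref{comm} extends to
$\mathcal A$. Write $\av{\phi}=\int\phi\,q^2d\lambda$. There are four steps.

\medskip\noindent{\em Step 1:}\quad Suppose $\av\rho=0$, so that $\lambda$ is
carried by $\{q=q_{cav}\}$. By Lemma \ref{chap}(ii) and continuity in $k$,
\eqref{comm} holds, for every $k\ge0$, for the field
\[
e^{ik\theta}(w^\perp-ikw)=\frac{iq_{cav}}2
\Big((1-k)e^{i(k+1)\theta}(1,-i)-(1+k)e^{i(k-1)\theta}(1,i)\Big)
\]
and its conjugate. With $p=\lambda(\Pi)$ and
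$\hat\lambda(t)=\int e^{it\theta}d\lambda$, this says
\[
(1-k)^2\big(p-|\hat\lambda(k+1)|^2\big)=(1+k)^2\big(p-|\hat\lambda(k-1)|^2\big).
\]
So $(p-|\hat\lambda(t)|^2)/t^2$ is $2$-periodic for $t>0$. It tends to zero at
infinity, hence vanishes. Since $|\hat\lambda|\le p\le1$, we get $p=1$ and
$|\hat\lambda|\equiv1$. Thus $\lambda$ is a unit Dirac mass.

From now on $\av\rho>0$. Let $\PP$ be the probability measure on
$\{\sigma>0\}$ with expectation $\E\phi=\av{\rho\phi}/\av\rho$. Any four
vectors satisfy
\[
(X\times X')(Q_1\times Q_2)=(Q_1\times X')(X\times Q_2)-(Q_2\times X')(X\times Q_1).
\]
Apply this to the $\lambda$-integrals of $m$, $w^\perp$, and two pairs in
$\mathcal A$ with coefficients $(a_1,\beta_1)$, $(a_2,\beta_2)$. By
\eqref{comm},
\begin{equation}\label{pfaff}
\av\rho\av{a_1\beta_2-a_2\beta_1}
=\av{a_1}\av{\rho\beta_2}-\av{a_2}\av{\rho\beta_1}.
\end{equation}

\medskip\noindent{\em Step 2:}\quad Suppose $\PP\{q<q_{cr}\}>0$. For $Q_k^w$
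and its conjugate, \eqref{pfaff} becomes
\[
\iint\Delta_k\,d\PP\,d\PP=0\qquad\text{for all }k>0 .
\]
If $\PP\{q\ge q_{cr}\}>0$, this contradicts Lemma \ref{ell}(ii)--(iii) for
large $n$. So $\PP$ is carried by subsonic states, and Lemma \ref{ell}(i)
shows that $\mu$ is constant almost surely. For $k$ near $k_1$ we then have
$\Delta_k=2y\psi(1-\cos k(\theta-\tilde\theta))$ with $y\psi>0$. Two
incommensurable values of $k$ show that $\theta$ is constant. Hence $\PP$ is a
Dirac mass.

\medskip\noindent{\em Step 3:}\quad Suppose $\PP\{q\ge q_{cr}\}=1$. For the
pairs \eqref{pm}, put $S^\pm(\kappa)=-\av{a^\pm}/\av{\rho\beta^\pm}$. Take two
of these pairs, at least one of which has the minus sign and so vanishes at
cavitation. Then \eqref{pfaff} reads
\begin{equation}\label{S}
S_2-S_1=\frac{\E[(\ell_2-\ell_1)\beta_1\beta_2]}{\E\beta_1\,\E\beta_2}.
\end{equation}
By Lemma \ref{hyp}, $S^-(2\kappa)\ge S^+(\kappa)$ and, for $\kappa<\kappa'$,
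\[
S^-(\kappa)-S^-(\kappa')\ge\frac14\Big(\frac1\kappa-\frac1{\kappa'}\Big)
\frac{\E[\beta^-_\kappa\beta^-_{\kappa'}]}{\E\beta^-_\kappa\,\E\beta^-_{\kappa'}} .
\]
The last quotient is continuous in $(\kappa,\kappa')$ and is at least $1$ on
the diagonal. Summing over fine partitions of $[\kappa,2\kappa]$, we obtain
\[
S^-(\kappa)-S^+(\kappa)\ge S^-(\kappa)-S^-(2\kappa)\ge\frac1{8\kappa}.
\]
The Wronskian $\mathcal W=(\ell^-+\ell^+)\beta^+\beta^-$ does not depend on
the state. So \eqref{S} gives $\E\beta^+\,\E\beta^-\le8\kappa\mathcal W$, that
is,
\[
\iint\frac{\beta^+(V)}{\beta^+(\tilde V)}\,
\frac{d\PP(V)\,d\PP(\tilde V)}{\kappa\,(\ell^-+\ell^+)(\tilde\mu)}\le8 .
\]
By Lemma \ref{hyp}, $(\ell^-+\ell^+)(\tilde\mu)$ stays bounded as
$\kappa\to\infty$, and the integrand tends to infinity wherever
$\theta+W>\tilde\theta+\tilde W$. By Fatou's lemma, $\theta+W$ is constant
almost surely. The symmetry $(\theta,\alpha)\mapsto(-\theta,-\alpha)$ of the
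entropy equations gives pairs which also lie in $\mathcal A$, by Step 3 of the
proof of Lemma \ref{mom}. They show in the same way that $\theta-W$ is
constant. Hence $\PP$ is a Dirac mass.

\medskip\noindent{\em Step 4:}\quad We now know that $\lambda$ is the sum of
$p\,\delta_{V_0}$, where $p>0$ and $\rho(V_0)>0$, and a measure on
$\{q=q_{cav}\}$. For small $k>0$, $m\times Q_k^w=\rho q^2\psi_ke^{ik\theta}$
is nonzero at $V_0$. Both $m$ and $Q_k^w$ vanish at cavitation, so
\eqref{comm} gives $p=p^2$. Therefore $\lambda=\delta_{V_0}$.
\end{proof}

For the far field we need an infinitesimal version of this result. Let
$\hat\Pi$ be the compactification of $\Pi\setminus\{V_\infty\}$ obtained by
adding the circle of directions at $V_\infty$ and one point $*$, which is
approached as $|V|\to\infty$. For an entropy pair $Q$, put
\[
Q^\circ=\frac{Q-Q_\infty}{g},
\]
extended to the circle by directional derivatives and to $*$ by the value
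$-Q_\infty$. A \emph{wave packet} is a pair $\int\chi_1(k)Q_k\,dk$ with
$\chi_1\in C_c(0,\infty)$, or the conjugate of such a pair. By Lemma
\ref{chap} and the Riemann-Lebesgue lemma, a wave packet tends to zero as
$|V|\to\infty$. So $Q^\circ$ is continuous on $\hat\Pi$ for wave packets.

\begin{proposition}\label{levy}
Let $q_\infty<q_{cr}$. If a finite nonnegative measure $\nu$ on $\hat\Pi$
satisfies $\int Q^\circ\times\tilde Q^\circ d\nu=0$ for all wave packets
$Q,\tilde Q$, then $\nu=0$.
\end{proposition}

\begin{proof}
Letting $\chi_1$ concentrate at a point, we extend the identity to
$\mathcal A_0$ by bounded convergence. Let $K$ be a small closed disc about
$V_\infty$, and let $\lambda$ be the restriction of $g^{-2}\nu$ to
$\Pi\setminus K$. Expanding $h(Q-Q_\infty)$ in the identity
$\int h(Q^\circ)d\nu=0$ gives \eqref{rank}. So Lemma \ref{mom} applies, and
the identity holds on $\mathcal A$.

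For $k>0$ take $Q=Q_k^w-\alpha_\infty m-\beta_\infty w^\perp$, where
$\alpha,\beta$ belong to $Q_k^w$. This pair vanishes at $V_\infty$. The
function $h(Q^\circ)$ is zero at $*$ and at cavitation, and elsewhere on
$\Pi\setminus\{V_\infty\}$
\[
-h(Q^\circ)=\rho q^2g^{-2}\,\Delta_k(V_\infty,V).
\]
Choose $k=k_n$ with $n$ large. By Lemma \ref{ell}(i) and (iii), this function
is nonnegative, and it is positive if $q\ne q_\infty$. Its extension to the
circle of directions is also positive, since by \eqref{Delta} the Hessian of
$\Delta_k(V_\infty,\cdot)$ at $V_\infty$ is positive definite. So $\nu$ is
carried by $*$, the cavitation line, and $\{q=q_\infty,\ \theta\ne0\}$. Two
incommensurable frequencies near $k_n$ eliminate the last set, as in Step 2
above. On the first two sets,
$m^\circ\times(Q_k^w)^\circ=g^{-2}(\rho q^2\psi_k)_\infty$ has a strict sign.
Hence $\nu=0$.
\end{proof}

\section{Compensated Compactness Framework on the Closed Phase Disc}

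Let $\mathbb D$ be the group of dyadic rationals. For $k\ge0$ we set $Q_k=0$
at $q=0$.

\begin{theorem}\label{frame}
Let $q_j\in[0,q_{cav}]$ and $\theta_j\in\R$ be measurable functions on an open
subset of $\R^2$. Suppose that $\dv Q_k(q_j,\theta_j)$ is precompact in
$H^{-1}_{loc}$ for every $k\in\mathbb D$, $k\ge0$. Then, along a subsequence,
$q_je^{ik\theta_j}$ converges almost everywhere for every $k\in\mathbb D$. In
particular, the velocities converge almost everywhere.
\end{theorem}

\begin{proof}
Since the angles may be unbounded, we compactify them. Let $\mathbb S$ be the
compact metrizable group of characters of the discrete group $\mathbb D$. It
contains $\R$ through $\theta\mapsto(k\mapsto e^{ik\theta})$. For
$\chi\in\mathbb S$, let $\vartheta_n=\arg\chi(2^{-n})\in(-\pi,\pi]$. For each
$n$, either $\vartheta_{n+1}=\vartheta_n/2$ or $|\vartheta_{n+1}|\ge\pi/2$.
Thus $2^n|\vartheta_n|$ is nondecreasing, and
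\begin{equation}\label{real}
\chi\notin\R\quad\Longrightarrow\quad
\chi(2^{-n})\not\to1\ \text{ and }\ 2^n|1-\chi(2^{-n})|\to\infty .
\end{equation}
For $\chi\notin\R$ and a continuous function $T$ on a compact interval $I$, it
follows that
\begin{equation}\label{wiener}
2^{-n}\sum_{k\in I\cap2^{-n}\mathbb Z}\chi(k)T(k)\to0 .
\end{equation}
To see this, approximate $T$ by step functions and sum geometric series.

Replacing $e^{ik\theta}$ by $\chi(k)$ and $e^{i\theta}$ by $\chi(1)$ makes
each $Q_k$, $0\le k\in\mathbb D$, a continuous function on
$[0,q_{cav}]\times\mathbb S$. A subsequence generates a Young measure on this
compact space. By the div-curl lemma \cite{Mur78,Tar}, at almost every point
the Young measure $\nu$ satisfies \eqref{comm} for these pairs and their
conjugates. It suffices to show that such a $\nu$ is either carried by
$\{q=0\}$ or is a Dirac mass.

Assume $\nu\{q>0\}>0$. The functions $h(Q_k)$ depend only on $q$ and are
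continuous in $k$. So \eqref{pos0} and \eqref{comm} give
\[
\Big|\int Q_k\,d\nu\Big|^2+\Big|\int Q_{\tau+k}\,d\nu\Big|^2\ge c_*>0
\]
for all small dyadic $k\ge0$. As in Wiener's lemma, write the squares as
double integrals and average over $k$. By \eqref{wiener}, $\nu\otimes\nu$
gives positive mass to the set where $q\tilde q>0$ and
$\chi/\tilde\chi\in\R$. Hence some coset $\chi_0\R$ has positive mass in
$\{q>0\}$. Choose its representative so that $\chi_0(1)=1$, and identify
$(0,q_{cav}]\times\chi_0\R$ with $\Pi$. Let $\lambda$ be the restriction of
$\nu$ to this set.

For a compact interval $I\subset[0,\infty)$, the sums
$2^{-n}\sum_{k\in I\cap2^{-n}\mathbb Z}\overline{\chi_0(k)}\,Q_k$ are
uniformly bounded. They converge to $\int_IQ_k(q,\theta)\,dk$ on the coset
and, by \eqref{wiener}, to zero elsewhere. Passing to the limit and then
shrinking the intervals, we find that $\lambda$ satisfies \eqref{comm} on all
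of $\mathcal A_0$. By Proposition \ref{young}, $\lambda$ is a unit Dirac mass,
and so $\nu=\lambda$.
\end{proof}

\section{Uniform Decay in the Far Field}

We first record a quantitative div-curl lemma. Fix $\eta\in C_c^\infty(D_2)$
with $0\le\eta\le1$ and $\eta=1$ on $D_1$.

\begin{lemma}\label{dc}
Let $X,\tilde X$ be bounded vector fields on $D_2$ with
$\dv X=\mathfrak n+\dv Y$ and $\dv\tilde X=\tilde{\mathfrak n}+\dv\tilde Y$,
where $\mathfrak n,\tilde{\mathfrak n}$ are measures. For $2<p<\infty$, with
all norms taken on $D_2$,
\[
\Big|\int\eta^2X\times\tilde X\Big|\le
C_p\big(\|X\|_{2}\|\eta\tilde X\|_{H^{-1}}+|\mathfrak n|(D_2)\|\tilde X\|_{p}
+\|Y\|_{2}\|\tilde X\|_{2}\big)+\cdots,
\]
where the dots stand for the same terms with the two fields interchanged.
\end{lemma}

\begin{proof}
Let $\phi=\Delta^{-1}\curl(\eta X)$ and
$\tilde\phi=\Delta^{-1}\curl(\eta\tilde X)$, defined by convolution with the
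gradient of the Newtonian kernel. The Helmholtz decomposition gives
\[
\int\eta^2X\times\tilde X=\int\eta X\cdot\nabla\tilde\phi
-\int\eta\tilde X\cdot\nabla\phi ,
\]
and
\[
\int\eta X\cdot\nabla\tilde\phi=-\int\tilde\phi\,X\cdot\nabla\eta
-\int\eta\tilde\phi\,d\mathfrak n+\int Y\cdot\nabla(\eta\tilde\phi).
\]
Now use the standard bounds $\|\tilde\phi\|_2\le C\|\eta\tilde X\|_{H^{-1}}$,
$\|\tilde\phi\|_\infty\le C_p\|\tilde X\|_p$, and
$\|\tilde\phi\|_{H^1}\le C\|\tilde X\|_2$.
\end{proof}

Let $O$ be a bounded Lipschitz open set such that $\R^2\setminus\bar O$ is
connected. For $R\ge1$ with $\bar O\subset D_R$, consider \eqref{visc} with
\begin{equation}\label{ext}
\Omega=D_R\setminus\bar O,\qquad\Gamma_1=\partial O,\qquad\Gamma_2=\partial D_R .
\end{equation}

\begin{proposition}\label{far}
Let $q_\infty<q_{cr}$ and $\frac12<b<1$. There is a constant $C$, independent
of $\e$ and $R$, such that every solution satisfies
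\[
E(r):=\Big(\frac1{\pi r^2}\int_{D_r}g(V)^2\Big)^{1/2}
\le C\big(r^{-b}+(Rr)^{-1/8}\big)\qquad\text{for }r\ge1 .
\]
\end{proposition}

\begin{proof}
Suppose not. Then for each $j\ge2$ there is a solution, with outer radius
$R_j$, such that $E(r)\ge j^2p_j(r)$ at some $r\ge1$, where
$p_j(r)=r^{-b}+(R_jr)^{-1/8}$. Since $E(r)\le\min\{1,R_j/r\}$, there is a
largest radius $r_j$ at which $E=jp_j$, and it lies beyond that $r$. With
$e_j=E(r_j)$ we have
\begin{equation}\label{ej}
e_j=jp_j(r_j)\le1/j,\qquad E(Tr_j)\le T^{-1/8}e_j\quad\text{for }T\ge1 .
\end{equation}

Let $V_j$ be the solution rescaled by the factor $r_j$. Let $Q$ be $Q_0$ or a
wave packet, and put $X_j=Q(V_j)-Q_\infty$, so that $|X_j|\le Cg(V_j)$. By
Proposition \ref{prod}, $\dv X_j=\mathfrak n_j+\dv Y_j$ with
$\|Y_j\|_2\le C/r_j=o(e_j)$. Fix $T\ge2$. The part of $|\mathfrak n_j|(D_T)$
not coming from $\Gamma_2$ is at most $C/r_j\le C(e_j/j)^{1/b}$. The circle
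$\Gamma_2$ contributes only if $R_j\le Tr_j$, and then it contributes at most
$C_Tr_j^{-1/2}\le C_T'(e_j/j)^2$. Thus
\begin{equation}\label{nj}
|\mathfrak n_j|(D_T)=o(e_j^{1/b}).
\end{equation}

Along a subsequence, $(w(V_j)-w_\infty)/e_j$ converges weakly in $L^2_{loc}$
to a field $\mathbf v$. The map $V\mapsto w$ is a local diffeomorphism at
$V_\infty$, and $Q$ is bounded. So, on all of $\Pi$,
\begin{equation}\label{lin}
Q-Q_\infty=\mathbf T_Q(w-w_\infty)+O(g^2)
\end{equation}
with a constant matrix $\mathbf T_Q$. Taking $Q=Q_0$, we obtain the linearized
equations
\[
\curl\mathbf v=0,\qquad
(1-M_\infty^2)\,\partial_x\mathbf v_1+\partial_y\mathbf v_2=0\qquad\text{in }\R^2 .
\]
Hence $\mathbf v$ is harmonic after a linear change of variables. By
\eqref{ej}, its mean square over $D_T$ tends to zero as $T\to\infty$.
Therefore $\mathbf v=0$.

By \eqref{lin}, $X_j/e_j\rightharpoonup0$ in $L^2(D_2)$ for every wave packet,
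and so $\|\eta X_j\|_{H^{-1}}=o(e_j)$. Choose $p>2$ with $2/p+1/b\ge2$. Since
$\|X_j\|_p\le Ce_j^{2/p}$, Lemma \ref{dc} and \eqref{nj} give
\[
e_j^{-2}\int\eta^2X_j\times\tilde X_j\to0
\]
for any two wave packets. The images of the measures
$e_j^{-2}\eta^2g(V_j)^2\,dxdy$ under $V_j$ are measures on $\hat\Pi$ with mass
between $\pi$ and $4\pi$. Any weak limit is nonzero and satisfies the
hypothesis of Proposition \ref{levy}. This is a contradiction.
\end{proof}

\section{Convergence to Entropy Solutions}

\begin{theorem}\label{main}
Let $1<\gamma<3$ and $\e_j\to0$.
\begin{enumerate}
\item[(i)] Let $O$ be a bounded Lipschitz open set with connected exterior,
and let $0<q_\infty<q_{cr}$. Let $V_j$ be any solutions of \eqref{visc} with
$\e=\e_j$ in the domains \eqref{ext}, with $R=R_j\to\infty$. Then a
subsequence of the velocities converges almost everywhere to the velocity $w$
of an entropy solution $(q,\theta)$ in $\R^2\setminus\bar O$. It satisfies the
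slip condition
\begin{equation}\label{slip}
\int_{\R^2\setminus\bar O}\rho\,w\cdot\nabla\varphi=0\qquad
\text{for all }\varphi\in C_c^\infty(\R^2)
\end{equation}
and, for every $\delta>0$, the far field condition
\begin{equation}\label{decay}
\int_{D_r\setminus\bar O}\big(|w-w_\infty|^2+\min\{1,\theta^2\}\big)
\le C_\delta\,r^\delta\qquad\text{for }r\ge1 .
\end{equation}

\item[(ii)] Let $\Omega,\Gamma_1,\Gamma_2$ be fixed as in Section 2, and let
$0<q_\infty<q_{cav}$. Let $V_j$ be any solutions of \eqref{visc} with
$\e=\e_j$. Then a subsequence of the velocities converges almost everywhere to
the velocity of an entropy solution in $\Omega$. We have
$\int_\Omega\rho\,w\cdot\nabla\varphi=0$ for all
$\varphi\in C_c^\infty(\R^2\setminus\bar\Gamma_2)$. Extended by $(q_\infty,0)$
outside $\Omega$, the solution satisfies $\dv Q^*\le0$ in
$\R^2\setminus\bar\Gamma_1$.
\end{enumerate}
In both cases the viscous solutions exist, by Theorem \ref{exist}, and hence
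so do these entropy solutions.
\end{theorem}

\begin{proof}
We treat the two cases together, with all functions defined on $\R^2$.

\medskip\noindent{\em Step 1: Convergence.}\quad By Proposition \ref{prod},
$\dv Q_k(V_j)$ is the sum of a sequence tending to zero in $H^{-1}$ and a
locally bounded sequence of measures. It is also bounded in $W^{-1,\infty}$.
Murat's lemma \cite{Mur81} states that such a sequence is precompact in
$H^{-1}_{loc}$. By Theorem \ref{frame}, along a subsequence and almost
everywhere, $q_j\to q$ and, where $q>0$, $e^{ik\theta_j}\to\chi(k)$ for all
$k\in\mathbb D$. Here $\chi$ is a measurable function with values in
$\mathbb S$. In particular the velocities converge. By Proposition
\ref{energy}, $\e_j\nabla V_j\to0$ in $L^2$. So \eqref{weak} yields \eqref{pf}
and the slip conditions.

Below, $k\in(0,1]$ is dyadic, $Q_k$ denotes the limit of $Q_k(V_j)$, and
$e^{-k\zeta}$ stands for $(q/q_{cav})^k\chi(k)$. Put
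\[
X=Q_k-Q_0,\qquad \tilde X=Q_{\tau+k}-Q_\tau,\qquad z_k=q\,|1-e^{-k\zeta}| .
\]
In case (i), $\Gamma_2$ leaves every compact set, and in case (ii) it is
fixed. So \eqref{small} gives
\begin{equation}\label{divX}
|\dv X|(\R^2)\le Ck,\qquad|\dv\tilde X|(\R^2)\le Ck^s .
\end{equation}
Let $g_0=\liminf g(V_j)$. In case (ii), $g_0$ has compact support. In case
(i), Proposition \ref{far} and Fatou's lemma apply. In both cases
\begin{equation}\label{g0}
\int_{D_r}g_0^2\le C_\delta r^\delta\qquad\text{for }r\ge1,\ \delta>0 .
\end{equation}
At a point where $g_0<1$, a subsequence of $V_j$ converges to a state at
distance $g_0$ from $V_\infty$. There $q\ge c_*$, the character $\chi$ is a
real number $\theta$ with $|\theta|\le g_0$, and $z_k\le Ck$. Let
$I_p(r)$ be the $L^p$ mean of $z_k$ over $D_r$. By \eqref{g0} and H\"older's
inequality, for $1\le p_1<p_2$,
\begin{equation}\label{hold}
I_{p_1}(r)\le Ck+o(1)\,I_{p_2}(r)\qquad\text{as }r\to\infty,
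\text{ uniformly in }k .
\end{equation}

\medskip\noindent{\em Step 2: The angle is real.}\quad By \eqref{diff} and
\eqref{pos0},
\[
|X|+|\tilde X|\le C(z_k+k),\qquad h(X)-c_0h(\tilde X)\ge c_*z_k^2-Ck^2 .
\]
Since $s>\frac12$, we can choose $p>2$ such that $b_1:=sp/(p-1)$ lies in
$(1,2)$. Rescale $D_{2r}$ to $D_2$, and apply Lemma \ref{dc} to each of
$X,\tilde X$ and its conjugate. Using \eqref{divX} and the embedding
$L^{4/3}\subset H^{-1}$, we get, for $r\ge1$,
\[
I_2(r)^2\le Ck^2+C\big(I_2(2r)+k\big)\big(I_{4/3}(2r)+k\big)
+Ck^s\big(I_2(2r)+k\big)^{2/p}.
\]
By \eqref{hold} and Young's inequality, there is $r_0$, independent of $k$,
such that $I_2(r)^2\le\frac12I_2(2r)^2+Ck^{b_1}$ for $r\ge r_0$. Since $z_k$
is bounded, iteration gives $I_2(r)^2\le Ck^{b_1}$.

Fix $p_0\in(1,b_1)$. The function
$\mathcal Z=\sum_{n\ge0}2^{np_0}z_{2^{-n}}^2$ then has bounded means over
$D_r$, $r\ge r_0$. Where $\mathcal Z<\infty$ and $q>0$, we have
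$\chi(2^{-n})\to1$. By \eqref{real}, $\chi$ is a real number $\theta$ there.
Set $\theta=0$ where $q=0$. If $|\zeta|>1$, choose $n$ with
$\frac12<2^{-n}|\zeta|\le1$; then $z_{2^{-n}}\ge c_*q$. Hence
$q^2|\zeta|^{p_0}\le C(1+\mathcal Z)$, and
\begin{equation}\label{q2}
\int_{D_r}q^2|\zeta|^{p_0}\le Cr^2\qquad\text{for }r\ge r_0 .
\end{equation}
Since $|w-w_\infty|+\min\{1,|\theta|\}\le Cg_0$, estimate \eqref{decay}
follows from \eqref{g0}.

\medskip\noindent{\em Step 3: Integrability of $q\theta$.}\quad We have
$Q_0=i(u+iv)(1,-i)+O(q^3)$. Put $\xi=i(u+iv)(e^{-k\zeta}-1)$, so that
$|\xi|=z_k$. By \eqref{diff},
\[
X=\xi\,(1,-i)+X',\qquad|X'|\le Ck(1+q^3|\zeta|),
\]
and therefore $\xi_x-i\xi_y=\dv X-\dv X'$. Rescale $D_{2r}$ to $D_2$ and
represent $\eta\xi$ by the Cauchy integral. The Cauchy kernel is in
$L^{p_0}_{loc}$, and its derivatives define operators bounded on $L^{p_0}$.
Thus
\[
\|\xi\|_{L^{p_0}(D_1)}\le C\big(\|\xi\|_{L^1(D_2)}+|\dv X|(D_2)
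+\|X'\|_{L^{p_0}(D_2)}\big).
\]
By \eqref{divX} and \eqref{q2}, this says $I_{p_0}(r)\le C(I_1(2r)+k)$. Using
\eqref{hold} and iterating as before, we find $I_{p_0}(r)\le Ck$ for large
$r$. As $z_k/k\to q|\zeta|$, Fatou's lemma gives
$q|\zeta|\in L^{p_0}_{loc}(\R^2)$.

\medskip\noindent{\em Step 4: The entropy inequality.}\quad Let
$0\le\varphi\in C_c^\infty(\R^2\setminus\bar\Gamma_1)$. Apply \eqref{id} to
the bounded pair $Q^*+R_k$ of \eqref{Rk}. For fixed $k$, its field $Y$ tends
to zero in $L^2$. The right side of \eqref{id} is linear in the pair. The part
due to $Q^*$ is nonnegative by the choice of $L$. The part due to $R_k$ is
$O(k^s)$, by \eqref{Rkb} and the argument of Proposition \ref{prod}. So the
limit satisfies
\[
\int(Q^*+R_k)(q,\theta)\cdot\nabla\varphi\ge-Ck^s\|\varphi\|_\infty .
\]
As $k\to0$, $R_k\to0$ pointwise, and $|Q^*+R_k|\le Cq(1+|\zeta|)$ by
\eqref{diff}. Step 3 and dominated convergence give
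$\int Q^*\cdot\nabla\varphi\ge0$.
\end{proof}

\begin{remark}
By \eqref{decay}, the part of $D_r$ in which the exterior flow is sonic,
supersonic, cavitating, or stagnant has area $O(r^\delta)$ for every
$\delta>0$.
\end{remark}

\begin{remark}
Case (ii) includes both domains considered in \cite{CSW}. The inequality
across $\Gamma_2$ is the far field condition, written as a boundary entropy
inequality of the type introduced by Dubois-LeFloch \cite{DL}.
\end{remark}

\section{Solvability of the Viscous Problem}

It remains to construct the approximations. We use two facts from linear
elliptic theory. First, on a bounded planar Lipschitz domain, an $H^1$
solution of the conormal problem for $\Delta\phi=\dv\mathbf f$ is H\"older
continuous up to the boundary if $\mathbf f$ and the boundary datum lie in
$L^p$ for all finite $p$ \cite{Nit}. Second, a continuous nonnegative weak
supersolution of a uniformly elliptic homogeneous equation in divergence form
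with bounded coefficients vanishes near each of its interior zeros. This
follows from the weak Harnack inequality \cite[Theorem 8.18]{GT}.

\begin{theorem}\label{exist}
For every $\e>0$, problem \eqref{visc} has a solution.
\end{theorem}

\begin{proof}
Extend $\rho=0$ and $q=q_{cav}$ to $\sigma\le0$. Then $F$ is bounded and
continuous on $\R^2$. Write $q\theta^\flat=\mathfrak a(V)\theta$, where
$\mathfrak a$ is continuous and $0\le\mathfrak a\le q_{cav}$. Given
$\tilde V\in H^1(\Omega)$, the Lax-Milgram theorem gives a unique
$V\in H^1(\Omega)$ such that
\begin{multline*}
\e\int_\Omega\nabla V:\nabla\phi+L\int_{\Gamma_2}V\cdot\phi
+\int_{\Gamma_1}\mathfrak a(\tilde V)\,\theta\,\phi_2\\
=\int_\Omega F(\tilde V):\nabla\phi+\int_{\Gamma_2}(LV_\infty-F_\infty\n)\cdot\phi
+\int_{\Gamma_1}w^\perp(\tilde V)\cdot\n\,\phi_2
\end{multline*}
for all $\phi$. Its $H^1$ norm is bounded independently of $\tilde V$. The
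embedding into $L^2(\Omega)$ and the trace into $L^2(\partial\Omega)$ are
compact, so $\tilde V\mapsto V$ is weakly continuous on a large closed ball of
$H^1$. The Schauder-Tychonoff theorem gives a fixed point, which satisfies
\eqref{weak}. Traces of $H^1$ functions lie in every $L^p(\partial\Omega)$,
$p<\infty$. So $V\in C(\bar\Omega)$ by the first fact. In particular, $\sigma$
is bounded and $q>0$.

We show that $\sigma>0$. Because $L\sigma_\infty>|m_\infty|$, the component
$\mathbf b_1=m_\infty\cdot\n+L(\sigma-\sigma_\infty)$ is negative on
$\Gamma_2$ wherever $\sigma$ is below a small positive number. On $\Gamma_1$
we have $\mathbf b_1=0$. The test function $\phi=(\min\{\sigma,0\},0)$
therefore shows that $\sigma\ge0$.

Since $\rho\le q_{cav}^2\sigma$, we can write $m=\sigma\mathbf d$ with
$\mathbf d$ bounded. Near a zero of $\sigma$ in $\bar\Omega$,
\[
\int_\Omega(\e\nabla\sigma-\sigma\mathbf d)\cdot\nabla\varphi\ge0
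\]
for all $\varphi\ge0$ with small support, including those that do not vanish
on $\partial\Omega$. At a boundary point, flatten the boundary by a
bi-Lipschitz map and reflect $\sigma$ evenly. The second fact then shows that
the zero set of $\sigma$ is relatively open in $\bar\Omega$. It is also
closed. It cannot be all of $\bar\Omega$, because $\phi=(1,0)$ gives
$\int_{\Gamma_2}\mathbf b_1=0$. Hence it is empty.
\end{proof}

\end{document}
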